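# Independent sets from approximate Gibbs compromises: graphs without large cliques and the Lovász theta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $K_r$-free graph with $n$ vertices and maximum degree $d$ has an independent set of size $\Omega\big(\frac nd\cdot\frac{\log d}{\log(r\log d)}\big)$, and that such a set can be found in randomized polynomial time. For $r\ge(\log d)^{\gamma}$ with $\gamma>0$ fixed, this is the bound proposed by Bansal, Gupta and Guruganesh. It follows that the Lovász theta relaxation has integrality gap $\widetilde O(d/\log^2d)$, and that it can be rounded within this factor in polynomial time for every $d$. We also show that oriented graphs have acyclic sets of size $\Omega(n\sqrt{\log d}/d)$. The proofs study laws that nearly fit a prescribed family of one-site conditional distributions.

## 1. Introduction

Logarithms are natural unless a base is shown. The notation $\widetilde O$ hides powers of $\log\log d$. For a function $w$ on vertices, $w(B)=\sum_{v\in B}w(v)$.

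### 1.1 Previous results

Let $G$ be a $K_r$-free graph with $n$ vertices and maximum degree $d$. The following lower bounds on $\alpha(G)\,d/n$ were known, up to absolute constants.

| Bound | Source |
|---|---|
| $\log d/(r\log\log d)$ | Shearer [15] |
| $\sqrt{\log d/\log r}$ | Bansal, Gupta and Guruganesh [6] |
| $(\log d)/r$ | Kang, refining OpenAI's 2026 proof of the Ajtai–Erdős–Komlós–Szemerédi conjecture (see [7]) |

Davies, Dhawan, Methuku, Nguyen and Seo [7] proved a weighted form of the last bound, with an algorithm running in time $2^{O(r^2)}n^{O(1)}$. Once $r\ge\log d$, only the square-root bound is nontrivial.

Bansal, Gupta and Guruganesh suggested that the truth is $\log d/\log r$, and posed the problem of closing the gap for $r\ge\log d$. Alon [2] had proved a bound of this form under the stronger hypothesis that all neighbourhoods are $r$-colourable.

The range $r=\operatorname{polylog}d$ governs the approximability of maximum independent set in graphs of maximum degree $d$.

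- Rounding the theta relaxation gives ratio $O(d\log\log d/\log d)$ in polynomial time [3, 10].
- Its integrality gap was known to be $\widetilde O(d/\log^{3/2}d)$ [6]. That proof is not constructive, and [6] asks for a matching algorithm.
- Ratio $\widetilde O(d/\log^2d)$ was known using a much larger relaxation and time $2^{O(d)}n^{O(1)}$ [5, 6].
- For large constant $d$, the Unique Games Conjecture implies hardness $\Omega(d/\log^2d)$ [4].

### 1.2 New results

In each theorem, $d\ge3$, the vertex weights $w\ge0$ are arbitrary, and $c,C>0$ are absolute constants. The algorithms are randomized and succeed with high probability. They run in time polynomial in the input size and $d$, with an exponent independent of $r$ and $d$.

**Theorem 1.** Let $r\ge3$. Every $K_r$-free graph $G=(V,E)$ of maximum degree at most $d$ has an independent set $I$ with
$$w(I)\ \ge\ c\,\frac{w(V)}d\cdot\frac{\log d}{\log(r\log d)} .$$
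Such a set can be found in polynomial time.

Fix $\gamma>0$. Theorem 1 gives the proposed factor $\log d/\log r$ for all $r\ge(\log d)^\gamma$. It is sharp up to a constant for $(\log d)^{1+\gamma}\le r\le d$ (Section 6.1). By linear programming duality, it also bounds the fractional chromatic number by $O(d\log(r\log d)/\log d)$.

**Theorem 2.** Let $G$ be any graph of maximum degree at most $d$, and let $\vartheta(G,w)$ be its weighted Lovász theta function. One can find in polynomial time an independent set $I$ with
$$\vartheta(G,w)\ \le\ C\,d\Big(\frac{\log\log d}{\log d}\Big)^2w(I).$$

This answers the algorithmic question of [6] with a better ratio than was asked for. The ratio matches the hardness bound of [4] up to a factor $O((\log\log d)^2)$. (When $d$ is within a logarithmic factor of $n$, Feige's algorithm [8] is better for the unweighted problem.)

An *oriented graph* is an orientation of a simple graph. A vertex set is *acyclic* if it induces no directed cycle.

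**Theorem 3.** Every oriented graph of maximum total degree at most $d$ has an acyclic set of weight at least $c\,w(V)\sqrt{\log d}/d$. Such a set can be found in polynomial time.

Aharoni, Berger and Kfir [1] conjecture acyclic sets of size $\Omega(n\log d/d)$. Erdős and Neumann-Lara conjecture a partition into $O(d/\log d)$ acyclic sets. The general bounds that I know of, such as Golowich's partition into $2d/5+O(1)$ sets [9], improve on the greedy bound only by constant factors.

For unit weights, Theorems 1 and 3 extend to average degree $d$: delete the vertices of degree above $2d$.

**What remains open.** I do not prove the factor $\log d/\log r$ when $r\to\infty$ with $r=(\log d)^{o(1)}$. In that range Theorem 1 improves on Kang's bound once $r/\log\log d\to\infty$. Theorem 3 is only partial progress on the two conjectures above. No bound on an integral chromatic number is claimed.

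### 1.3 Method

Muré [14] works with models specified by one-coordinate conditional kernels $\kappa_i$ rather than by a joint law. He judges a candidate law $P$ by its misfit $\sum_i\|\kappa_iP_{-i}-P\|_2^2$, where $P_{-i}$ is the marginal of $P$ off coordinate $i$. The random-scan sampler replaces $P$ by the average of the laws $\kappa_iP_{-i}$. He shows that its stationary law, when unique, is the optimal compromise between the kernels.

Our $L^1$ misfit resembles his, and we borrow his terminology. In Muré's setting a joint law need not exist. Ours exists, but we have no efficient way to sample it. We therefore design kernels for which *every* law of small misfit yields a large independent set. The sampler reaches such a law in polynomial time, whether or not it mixes.

The kernels govern two populations. One is an independent set. The other consists of "ghosts", which repel each other weakly and repel the independent set more strongly, as in a Widom–Rowlinson mixture. Ghosts face no hard constraints, so Jensen's inequality shows that the combined population is large. The main step shows that almost no ghost has a neighbour in the independent set. Ghosts thus mark free vertices, and this forces the independent set to be large too.

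Several ingredients have earlier sources. Lemma 4 is the entropy argument for locally stationary distributions of Liu, Mohanty, Raghavendra, Rajaraman and Wu [12], who applied it to triangle-free graphs (see also [16]). Identity (1) is an approximate Georgii–Nguyen–Zessin formula. Lemma 6 is a variant of the neighbourhood argument of Shearer [15] and Alon [2].

## 2. Approximate compromises

Consider $M$ sites. Let $\Omega$ be a nonempty family of sets of sites that is closed under taking subsets. Its members are called *states*. Write $\sigma+i$ and $\sigma-i$ for adding and removing a site.

Let $\Phi:\Omega\to(0,1]$ satisfy $\Phi(\emptyset)=1$, and suppose that adding a site never increases $\Phi$. Define the *odds*
$$b_i(\sigma)=\Phi(\sigma+i)/\Phi(\sigma)\le1$$
when $i\notin\sigma$ and $\sigma+i\in\Omega$. Put $b_i(\sigma)=0$ otherwise.

Given the configuration $\tau$ on the other sites, the kernel $\kappa_i$ occupies site $i$ with probability $b_i(\tau)/(1+b_i(\tau))$. For a law $P$ on $\Omega$, define
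$$\operatorname{Mis}(P)=\sum_i\|\kappa_iP_{-i}-P\|_1
=\sum_i\sum_{\tau\not\ni i}\frac{2\,|P(\tau+i)-b_i(\tau)P(\tau)|}{1+b_i(\tau)} .$$
Call $P$ an *$\varepsilon$-compromise* if $\operatorname{Mis}(P)\le\varepsilon$. Since $b_i\le1$, every $\varepsilon$-compromise satisfies the **insertion identity**: for every function $f$,
$$\Big|\,\mathbb E\sum_i b_i(\sigma)f(i,\sigma)-\mathbb E\sum_{i\in\sigma}f(i,\sigma-i)\Big|\le\varepsilon\|f\|_\infty. \tag{1}$$

**Lemma 4.** Start the random-scan sampler at $\emptyset$ and stop it at a uniformly random time in $\{0,\dots,R-1\}$, where $R\ge2M^3/\varepsilon^2$. The law of its output is an $\varepsilon$-compromise.

*Proof.* The successive laws satisfy $P^{t+1}=\frac1M\sum_i\kappa_iP^t_{-i}$. Let $\nu$ be the law proportional to $\Phi$, and let $D$ denote relative entropy. The chain rule and Pinsker's inequality give
$$D(P\|\nu)-D(\kappa_iP_{-i}\|\nu)=D(P\|\kappa_iP_{-i})\ge\tfrac12\|P-\kappa_iP_{-i}\|_1^2 .$$
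By convexity of $D$ and Cauchy–Schwarz,
$$D(P^t\|\nu)-D(P^{t+1}\|\nu)\ge\frac{\operatorname{Mis}(P^t)^2}{2M^2}.$$
Also $D(P^0\|\nu)=\log\sum_\sigma\Phi(\sigma)\le M$. Hence $\sum_t\operatorname{Mis}(P^t)^2\le2M^3$. Since $\operatorname{Mis}$ is convex, the average of $P^0,\dots,P^{R-1}$ has misfit at most $\sqrt{2M^3/R}$. ∎

## 3. Two populations

Let $G=(V,E)$ have $n$ vertices and maximum degree at most $d$. Write $N(v)$ for the open neighbourhood of $v$. The next definition lets us prove Theorems 1 and 3 together. For Theorem 1, one may simply read $H=G$, $\pi=\mathrm{id}$ and $\mu\equiv1$.

**Definition.** A *$K$-system over $G$* consists of a finite graph $H$ on a set $U$, a map $\pi:U\to V$, and activities $\mu:U\to(0,1]$ satisfying (S1) and (S2) below. For an independent set $S$ of $H$, let $F(S)$ be the set of $x\notin S$ such that $S+x$ is independent.

**(S1)** Each fibre $\pi^{-1}(v)$ is a clique of total activity at most $2$ and contains an element $v^\circ$ of activity $1$. All other edges of $H$ join fibres over adjacent vertices of $G$.

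**(S2)** Let $S$ be independent in $H$, let $z\in V$, and let $q:N(z)\to[0,1]$. Put $a_x=\mu_x\,q(\pi x)$ for $x\in F(S)\cap\pi^{-1}N(z)$, and $a_x=0$ otherwise. Then
$$\Big(\sum_xa_x\Big)^2\le K\Big(1+\sum_{xx'\notin E(H)}a_xa_{x'}\Big).$$
The last sum is over ordered pairs and includes $x=x'$.

The restriction of a $K$-system to an induced subgraph of $G$ is again a $K$-system.

From now on, $d$ exceeds a large absolute constant and $L=\lceil\log d\rceil$. For bounded $d$, Theorems 1–3 follow from the greedy algorithm, which finds an independent set of weight at least $w(V)/(d+1)$.

**Theorem 5.** Given a $K$-system over $G$ with $K\ge L^5$ and weights $w\ge0$, one can find in randomized polynomial time an independent set $S$ of $H$ with
$$w(\pi S)\ge\frac{w(V)\log d}{2000\,d\log K}.$$

To prove this, take the sites to be the disjoint union of $U$ and $V$. A state is a pair $\sigma=(S,T)$, where $S$ is independent in $H$ and $T\subseteq V$ is arbitrary. The members of $T$ are the ghosts. By (S1), $\pi$ is injective on $S$. Put
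$$X_v=|T\cap N(v)|,\qquad Y_v=|\pi S\cap N(v)|,\qquad\lambda=d^{-3/4},$$
and define
$$\Phi(S,T)=\Big(\prod_{x\in S}\mu_x\Big)\,\lambda^{|T|}\,K^{-|E(G[T])|-4\sum_{v\in T}Y_v}.$$
The odds of a site $x\in U$ and of a ghost site $v\in V$ are, respectively,
$$a_x=\mathbf 1[x\in F(S)]\,\mu_xK^{-4X_{\pi x}},\qquad
g_v=\mathbf 1[v\notin T]\,\lambda K^{-X_v-4Y_v}.$$
Write $A_v=\sum_{\pi x=v}a_x$, so that $A_v\le2K^{-4X_v}$. As usual, $A(B)$ and $g(B)$ denote sums over $B\subseteq V$.

Set $\varepsilon=d^{-5}$ and $\delta=nd^{-3}$, and note that $K^{-L}\le\varepsilon$. **Fix any $\varepsilon$-compromise $P$**, and put
$$s=\mathbb E|S|,\qquad t=\mathbb E|T|.$$
Every use of (1) below has $\|f\|_\infty=O(d^2)$, so its error is $O(\delta)$. All implied constants are absolute.

## 4. The populations are rarely adjacent

The first lemma says that a neighbourhood rarely contains a large, sparse supply of ghost odds. Such a supply would allow many successive insertions, each leading to a much more likely set of states.

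**Lemma 6.** For each $v$ there is an event of probability at most $3\varepsilon$ outside which either $X_v>L$ or
$$g(N(v))\le4LK^3+K^{-3}\sum_{z\in N(v)}g_z\,g(N(z)). \tag{2}$$

*Proof.* For $0\le j\le L$, let $\Omega_j$ be the set of states with $X_v\le L+j$ that have a *witness*: a set $Q\subseteq N(v)$ with
$$g(Q)\ge2K^3(2L-j),\qquad g(Q\cap N(y))\le K^3\quad\text{for all }y\in Q .$$

Let $j<L$, and fix a witness $Q(\sigma)$ for each $\sigma\in\Omega_j$. Suppose we add a new ghost $y\in Q(\sigma)$. This leaves $g$ unchanged on $Q(\sigma)\setminus(N(y)\cup\{y\})$, and the discarded part had mass at most $K^3+1\le2K^3$. Hence $\sigma+y\in\Omega_{j+1}$.

Apply (1) on the ghost sites with $f(y,\sigma)=\mathbf 1[\sigma\in\Omega_j,\ y\in Q(\sigma)]$. A state in $\Omega_{j+1}$ has at most $2L$ ghosts in $N(v)$. Therefore
$$2K^3L\,P(\Omega_j)\le2L\,P(\Omega_{j+1})+\varepsilon .$$
Iterating gives $P(\Omega_0)\le K^{-3L}+2\varepsilon\le3\varepsilon$.

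Now suppose that $X_v\le L$ and $\sigma\notin\Omega_0$. The set $Q=\{z\in N(v):g(N(z))\le K^3\}$ is not a witness, so $g(Q)<4LK^3$. Every other $z\in N(v)$ satisfies $g_z\le K^{-3}g_z\,g(N(z))$. This proves (2). ∎

The next lemma is the only place where (S2) is used.

**Lemma 7.**
$$\mathbb E\sum_{z\in V}g_z\,A(N(z))\,g(N(z))\le K^6\big(L^2t+O(\delta)\big).$$

*Proof.* We first show that
$$\mathbb E\sum_{z\in T}A(N(z))^2\le K\,\mathbb E\sum_{z\in T}(1+Y_z^2)+O(K\delta). \tag{3}$$
If $x\in F(S)$, and $x'\ne x$ is not adjacent to $x$ in $H$, then $a_{x'}(\sigma+x)=a_{x'}(\sigma)$. Also $a_x^2\le a_x$. So (S2), with $q(v)=K^{-4X_v}$, gives
$$A(N(z))^2\le K\Big(1+\sum_{x:\,\pi x\in N(z)}a_x(\sigma)\big[1+A(N(z))(\sigma+x)\big]\Big).$$
Sum over $z\in T$ and take expectations. Applying (1) to the site $x$ turns the resulting double sum into
$$\mathbb E\sum_{z\in T}Y_z\big[1+A(N(z))\big]+O(\delta).$$
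A second application, with $f(x,\sigma)=\sum_{z\in T\cap N(\pi x)}Y_z$, gives
$$\mathbb E\sum_{z\in T}Y_zA(N(z))=\mathbb E\sum_{z\in T}Y_z(Y_z-1)+O(\delta).$$
This proves (3).

For distinct ghost sites $y,y'$ with $y\notin T$, we have $g_{y'}(\sigma)\le Kg_{y'}(\sigma+y)$. Hence
$$g(N(z))^2\le K\sum_{y\in N(z)}g_y(\sigma)\big[1+g(N(z))(\sigma+y)\big].$$
The same two applications of (1), now on ghost sites, give
$$\mathbb E\sum_{z\in T}g(N(z))^2\le K\,\mathbb E\sum_{z\in T}X_z^2+O(K\delta). \tag{4}$$

Next we bound the counts. Neither $X_z$ nor $Y_z$ depends on whether $z\in T$. If $X_z+Y_z>L$, then $g_z\le K^{-L}\le\varepsilon$. So by (1), ghosts with $X_z+Y_z>L$ contribute $O(nd^2\varepsilon)=O(\delta)$ to $\mathbb E\sum_{z\in T}(1+X_z^2+Y_z^2)$. The other ghosts contribute at most $2L^2t$.

Combining this with (3), (4) and $2xy\le x^2+y^2$, we obtain
$$\mathbb E\sum_{z\in T}A(N(z))\,g(N(z))\le K\big(L^2t+O(\delta)\big).$$
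Finally, removing the ghost $z$ multiplies $A(N(z))$ by exactly $K^4$ and $g(N(z))$ by exactly $K$. Applying (1) with $f(z,\sigma)=A(N(z))\,g(N(z))$ proves the lemma. ∎

**Lemma 8.**
$$\mathbb E\sum_{y\in T}Y_y\le\frac{4Ls+L^2t}{K}+O(\delta).$$

*Proof.* We have $\sum_{y\in T}Y_y=\sum_{x\in S}X_{\pi x}$. Apply (1), first on $U$ and then on the ghost sites:
$$\begin{aligned}
\mathbb E\sum_{y\in T}Y_y&=\mathbb E\sum_{y\in T}A(N(y))+O(\delta)\\
&=K^{-4}\,\mathbb E\sum_yg_yA(N(y))+O(\delta)\\
&=K^{-4}\,\mathbb E\sum_vA_v\,g(N(v))+O(\delta).
\end{aligned}$$
Always $A_v\,g(N(v))\le2d$, and this product is at most $2d\varepsilon$ when $X_v>L$. So by Lemma 6, the cases in which (2) fails contribute $O(nd\varepsilon)=O(\delta)$ to the last expectation. Therefore
$$\mathbb E\sum_vA_v\,g(N(v))\le4LK^3\,\mathbb E\sum_vA_v+K^{-3}\,\mathbb E\sum_zg_zA(N(z))\,g(N(z))+O(\delta).$$
By (1), $\mathbb E\sum_vA_v\le s+\varepsilon$. Substituting this and Lemma 7 finishes the proof. ∎

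## 5. Proof of Theorem 5

### 5.1 Two inequalities at each vertex

Put
$$s_v=P(v\in\pi S),\qquad t_v=P(v\in T),\qquad c_v=P(v\in T,\ Y_v\ge1).$$
By (1), $\mathbb Eg_v\le t_v+\varepsilon$. Treating the event $v\in T$ separately, we get
$$\lambda\,\mathbb EK^{-X_v-4Y_v}\le2t_v+\varepsilon. \tag{5}$$

If $Y_v=0$ and $v\notin\pi S$, then $v^\circ\in F(S)$ by (S1), so $a_{v^\circ}=K^{-4X_v}$. Hence
$$\mathbb E\big[K^{-4X_v}\mathbf 1[Y_v=0]\big]\le\mathbb Ea_{v^\circ}+s_v\le2s_v+\varepsilon .$$
The weighted arithmetic–geometric mean inequality gives
$$\lambda K^{-X_v}=(1/d)^{3/4}\,(K^{-4X_v})^{1/4}\le\frac3{4d}+\frac14K^{-4X_v}.$$
By (1), $t_v-c_v\le\mathbb E\big[\lambda K^{-X_v}\mathbf 1[Y_v=0]\big]+\varepsilon$. These three inequalities imply
$$t_v\le c_v+s_v+\frac1d. \tag{6}$$

### 5.2 Comparable weights

Suppose first that
$$1\le w(v)\le L^2\quad\text{and}\quad w(N(v))\le2d\,w(v)\qquad\text{for all }v. \tag{7}$$
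Unit weights satisfy this. Define the normalized population sizes
$$u=\frac d{w(V)}\sum_vw(v)s_v,\qquad u'=\frac d{w(V)}\sum_vw(v)t_v .$$
We have $\sum_vc_v\le\mathbb E\sum_{y\in T}Y_y$. Lemma 8 and $K\ge L^5$ therefore give
$$\frac d{w(V)}\sum_vw(v)c_v\le\frac{4L^3}Ku+\frac{L^4}Ku'+O\Big(\frac{L^2}{d^2}\Big)\le\frac{u+u'+1}2 .$$
Summing (6) with weights now yields $u'\le3u+3$.

By (7),
$$\sum_vw(v)\,\mathbb E(X_v+4Y_v)=\sum_y(t_y+4s_y)\,w(N(y))\le2\,w(V)\,(u'+4u).$$
Average (5) with weights $w$, apply Jensen's inequality, and multiply by $d$. The result is
$$d^{1/4}K^{-2u'-8u}\le2u'+1 .$$
Consequently
$$d^{1/4}\le(6u+7)\,K^{14u+6}\le K^{15u+7},
\qquad\text{so}\qquad
u\ge\frac{\log d}{60\log K}-\frac12 .$$

By Lemma 4, we can sample $S$ from an $\varepsilon$-compromise in polynomial time. Its expected weight is $u\,w(V)/d$. The greedy algorithm gives an independent set of $G$ of weight at least $w(V)/(2d)$, and $v\mapsto v^\circ$ lifts it to an independent set of $H$. The better of these two sets has expected weight at least
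$$\max\Big(u,\frac12\Big)\frac{w(V)}d\ \ge\ \frac{2k\,w(V)}d,\qquad\text{where }k=\frac{\log d}{240\log K}.$$

Its weight never exceeds $w(V)$, so it reaches half its expectation with probability at least $1/(4d)$. Polynomially many repetitions therefore find a set of weight at least $k\,w(V)/d$ with high probability. Rounding the update probabilities to polynomially many bits changes the whole run only with negligible probability.

### 5.3 Arbitrary weights

Discard the vertices of weight zero. Then discard, simultaneously, every $v$ with $w(N(v))>2d\,w(v)$. Their total weight is at most $\sum_vw(N(v))/(2d)\le w(V)/2$. The second condition in (7) now holds in every induced subgraph of what remains.

Split the remaining vertices into bands $\{v:L^{2i}\le w(v)<L^{2i+2}\}$ for $i\in\mathbb Z$. Keep either the even bands or the odd bands, retaining weight at least $w(V)/4$.

Process the retained bands from heaviest to lightest. In each band, delete the neighbours of all vertices chosen so far. Rescale the weights and apply Section 5.2 to the rest of the band. By (S1), the union $S$ of the resulting sets is independent in $H$.

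Each deleted vertex weighs at most $L^{-2}$ times as much as some chosen neighbour. The total deleted weight is thus at most $d\,w(\pi S)/L^2$. Hence
$$w(\pi S)\ge\frac kd\Big(\frac{w(V)}4-\frac{d\,w(\pi S)}{L^2}\Big).$$
Since $k\le L^2$, this gives $w(\pi S)\ge k\,w(V)/(8d)$. Theorem 5 follows. ∎

## 6. Applications

### 6.1 Proof of Theorem 1

Take $H=G$, $\pi=\mathrm{id}$ and $\mu\equiv1$. Then (S1) holds. The Motzkin–Straus theorem [13] states that if $G$ is $K_r$-free and $a\ge0$, then
$$\sum_{(x,x'):\,xx'\in E}a_xa_{x'}\le\Big(1-\frac1{r-1}\Big)\Big(\sum_xa_x\Big)^2 .$$
So (S2) holds with $K=\max(r,L^5)$. Since $\log K=O(\log(r\log d))$, Theorem 5 gives the result. ∎

**Sharpness.** As in [6], we use disjoint copies of a Ramsey graph. Fix $\gamma>0$, let $d$ be large, and suppose $(\log d)^{1+\gamma}\le r\le d$. On $m=d+1$ vertices, make each pair a non-edge independently with probability $p=3\log m/(r-1)$.

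The expected number of $r$-cliques is at most $m^re^{-pr(r-1)/2}=m^{-r/2}$. For $j=1+\lceil3\log m/\log(1/p)\rceil$, the expected number of independent $j$-sets is at most $m^jp^{j(j-1)/2}\le m^{-j/2}$. So some outcome has neither.

Since $\log(1/p)=\Omega_\gamma(\log r)$, disjoint copies of this graph have independence number $O_\gamma\big(\frac nd\cdot\frac{\log d}{\log r}\big)$.

### 6.2 Proof of Theorem 2

The number $\vartheta(G,w)$ is the maximum of $\sum_vw(v)x_v$ over vectors $y_0$ and $(y_v)_{v\in V}$ satisfying
$$\|y_0\|=1,\qquad x_v=\|y_v\|^2=\langle y_v,y_0\rangle,\qquad\langle y_u,y_v\rangle=0\ \text{ for }uv\in E .$$
It is an upper bound on the weight of every independent set. Compute, in polynomial time, a feasible solution of at least half the optimal value.

Put $\eta=4\log\log d/\log d$. Following [5, 6], split $V$ into
$$V_0=\{v:x_v<\log^{-2}d\},\qquad V_1=\{v:\log^{-2}d\le x_v<\eta\},\qquad V_2=\{v:x_v\ge\eta\}.$$
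We find an independent set $I_j$ in each $V_j$.

*The set $V_0$.* The greedy algorithm gives $w(I_0)\ge w(V_0)/(d+1)$.

*The set $V_1$.* On a clique in $V_1$, the vectors $y_v/\|y_v\|$ are orthonormal. Bessel's inequality, applied to $y_0$, shows that the $x_v$ on the clique sum to at most $1$. So $G[V_1]$ has clique number at most $\log^2d$. Theorem 1 gives
$$w(I_1)=\Omega\Big(\frac{w(V_1)\log d}{d\log\log d}\Big).$$

*The set $V_2$.* We use the Gaussian rounding of [10, 11]. Write $y_v=x_vy_0+\sqrt{x_v(1-x_v)}\,e_v$, where $e_v$ is a unit vector orthogonal to $y_0$. For an edge $uv$ inside $V_2$, the constraint $\langle y_u,y_v\rangle=0$ forces $\langle e_u,e_v\rangle\le-\eta$.

Let $\xi$ be a standard Gaussian vector and put $\tau=\sqrt{2\log d-5\log\log d}$. Mark $v$ if $\langle\xi,e_v\rangle\ge\tau$. Each vertex is marked with probability
$$\Omega(e^{-\tau^2/2}/\tau)=\Omega(\log^2d/d).$$
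For an edge $uv$ we have $\|e_u+e_v\|^2\le2(1-\eta)$. Since $\tau^2\ge\log d$, both ends are marked with probability at most
$$e^{-\tau^2/(1-\eta)}\le e^{-\tau^2}e^{-\eta\tau^2}\le\frac{\log d}{d^2}.$$
Keep the marked vertices that have no marked neighbour. Each vertex is kept with probability $\Omega(\log^2d/d)$. Repetition gives $w(I_2)=\Omega(w(V_2)\log^2d/d)$.

Let $I$ be the heaviest of the three sets. Then
$$\frac{\vartheta(G,w)}2\le\frac{w(V_0)}{\log^2d}+\eta\,w(V_1)+w(V_2)=O\Big(\frac{d\,(\log\log d)^2}{\log^2d}\Big)\,w(I).\qquad∎$$

### 6.3 Proof of Theorem 3

Let $G$ be the underlying graph. Put $h=\lceil\sqrt{\log_2d}\,\rceil$ and $\rho=2^{-h-1}$.

Let $U$ consist of the pairs $(v,J)$, where $v\in V$ and $J\subseteq[0,1)$ is a half-open dyadic interval of length $2^{-j}$ with $0\le j\le h$. Call $j$ the *level* of $J$. Set $\pi(v,J)=v$ and $\mu_{(v,J)}=\rho^j$.

Make each fibre a clique of $H$. For each arc $u\to v$, join $(u,J)$ to $(v,J')$ unless $J$ lies entirely to the left of $J'$. In an independent set of $H$, the intervals move strictly to the right along every arc. Its projection is therefore acyclic.

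Each fibre has total activity $\sum_j2^{-hj}\le2$, and its level-zero element has activity $1$. So (S1) holds.

Now take weights $a$ as in (S2), and write $Z=\sum_{xx'\notin E(H)}a_xa_{x'}$. The elements of level $h$ have total weight at most $d\,2^{-h^2}\le1$. For each of the fewer than $2^h$ intervals $J$ of smaller level, put $m_J=\sum_va_{(v,J)}$. Let $J_0$ and $J_1$ be the left and right halves of $J$.

Shrinking an interval creates no new conflict with $S$. Hence, if $a_{(v,J)}>0$, then
$$a_{(v,J_0)}=a_{(v,J_1)}=\rho\,a_{(v,J)}.$$
For $u\ne v$, at most one of the arcs $u\to v$ and $v\to u$ is present. So at least one of the pairs
$$\{(u,J_0),(v,J_1)\},\qquad\{(v,J_0),(u,J_1)\}$$
is a non-edge of $H$. Different choices of $(J,\{u,v\})$ give different non-edges. The diagonal terms $a_{(v,J)}^2$ already occur in $Z$. It follows that $\sum_Jm_J^2\le\rho^{-2}Z$.

By Cauchy–Schwarz,
$$\Big(\sum_xa_x\Big)^2\le2+2^{h+1}\sum_Jm_J^2\le2^{3h+3}(1+Z).$$
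Thus (S2) holds with $K=\max(2^{3h+3},L^5)$. Since $\log K=O(\sqrt{\log d})$ and $|U|\le2^{h+1}n$, Theorem 5 completes the proof. ∎
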